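\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fB}{\mathfrak{B}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[An ending lamination theorem for correspondences]{An ending lamination theorem for\\ holomorphic correspondences}
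\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mj and Mukherjee embedded the Teichm\"uller space of a punctured sphere in a space of algebraic correspondences, by mating its Fuchsian groups with a fixed polynomial, and asked what lies on the boundary of this Bers slice. We classify the boundary. For each polynomial $P$ in the principal hyperbolic component, every correspondence in the closure of the slice is the mating of $P$ with exactly one Kleinian group, and this gives a bijection with the classical Bers compactification. In particular, these correspondences are classified by their end invariants. The groups and the correspondences are not related by quasiconformal surgery. The proof rests instead on a priori bounds for a degenerate Beltrami equation, which hold uniformly over the Bers compactification.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

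\section{Introduction}

Fatou \cite{Fat29} proposed that Kleinian groups and rational maps be studied together, as two instances of the iteration of algebraic correspondences. Sullivan \cite{Sul85} later organized the parallels between the two subjects into a dictionary. Correspondences that act as a group on one part of the sphere and as a polynomial on another were discovered by Bullett and Penrose \cite{BP94}, and have since been studied in depth \cite{BL20,LLM24}. Mj and Mukherjee \cite{MM25} constructed such \emph{matings} for punctured sphere groups. By fixing the polynomial and varying the group, they embedded Teichm\"uller space in a space of correspondences, as Bers had embedded it in a space of Kleinian groups. Luo, Mj and Mukherjee \cite{LMM25} showed that this new Bers slice is precompact.

The boundary of the classical slice is described by the ending lamination theorem \cite{Min10,BCM12}. For the new slice, the following questions were posed in \cite[Question~7.3]{MM25} and \cite[\S1.3]{LMM25}.

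\begin{question}\label{qn}\leavevmode
\begin{enumerate}
\item Which correspondences lie on the boundary of the slice? Are they all matings of the polynomial with Kleinian groups?
\item Is there an ending lamination theorem that classifies them?
\item Are their limit sets locally connected, and can these sets support quasiconformal deformations?
\end{enumerate}
\end{question}

The aim of this paper is to answer all three questions for punctured spheres.

\subsection*{The two slices}
Let $\Sigma$ be the sphere with $q+1\geq4$ punctures, and put $p=2q$ and $d=p-1$. Fix a Fuchsian group $\Gamma_0$ uniformizing $\Sigma$ on the exterior disk $\D^*$, with side-pairings $g_1,\dots,g_p$ and Bowen--Series map $A$ (see Section~\ref{slices_sec}).

The \emph{Bers compactification} $\overline{\cB}$ consists of the univalent maps $\phi(z)=z+O(1/z)$ of $\D^*$ that conjugate each $\gamma\in\Gamma_0$ to a M\"obius map $\rho(\gamma)$. We identify $\phi$ with the marked Kleinian group $G=\rho(\Gamma_0)$. Its domain of discontinuity consists of the invariant component $\Delta=\phi(\D^*)$ and a remainder $\Omega^+$, which may be empty. Its limit set is $\Lambda=\partial\Delta$. The quasi-Fuchsian groups form the Bers slice $\cB\cong\mathrm{Teich}(\Sigma)$.

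Now fix a polynomial $P$ in the principal hyperbolic component $\mathcal H_d$. Let $\beta:\D^*\to\D^*$ be the Blaschke product that models $P$ on the interior of its filled Julia set. The matings of \cite{MM25} are the correspondences
$$
\mathfrak C_R:\quad \frac{R(w)-R(1/z)}{w-1/z}=0
$$
for certain rational maps $R$ of degree $p$. Suitably normalized, these maps form the \emph{Bers slice of correspondences} $\fB(P)\subset\mathrm{Rat}_p(\C)$. The map $R$ pushes $\mathfrak C_R$ down to the $p$-valued map
$$
F_R=R\circ\eta\circ R^{-1},\qquad \eta(z)=1/z,
$$
and the grand orbits of $\mathfrak C_R$ are the $R$-preimages of the orbits of $F_R$. For every $R$ in the closure $\overline{\fB(P)}$, a distinguished branch of $F_R$ is conjugate to $\beta$ by a conformal map $\psi_R:\D^*\to U_R$ (Lemma~\ref{closure_lem}). The \emph{limit set} of $\mathfrak C_R$ is $R^{-1}(\partial U_R)$.

\begin{definition}\label{mating_def}
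We say that $R\in\overline{\fB(P)}$ is a \emph{mating} of $P$ and $G\in\overline{\cB}$ if there is a homeomorphism $\Phi$ of $\Ch$, conformal on $\Omega^+$ and with $\Phi(\Delta)=U_R$, such that
\begin{enumerate}
\item $F_R(\Phi(z))=\{\Phi(\rho(g_s)z):1\leq s\leq p\}$ for every $z\notin\Delta$, and
\item $\psi_R^{-1}\circ\Phi\circ\phi$ extends continuously to $\mathbb S^1$ as the conjugacy from $A$ to $\beta$ that fixes $1$.
\end{enumerate}
\end{definition}

Thus the dynamics is that of $P$ on $U_R$, and that of $G$ on the complement.

\subsection*{The closure of the slice}
Our first theorem answers the first part of Question~\ref{qn}.

\begin{thmx}[The closure of the Bers slice]\label{thmA}
Let $P\in\mathcal H_d$. Every $R\in\overline{\fB(P)}$ is a mating of $P$ and exactly one group $G\in\overline{\cB}$. The resulting map $\overline{\fB(P)}\to\overline{\cB}$ is a bijection, and it extends the identification of the two slices with $\mathrm{Teich}(\Sigma)$.
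\end{thmx}

We write $R_G$ for the point corresponding to $G$.

\subsection*{End invariants}
A \emph{system of end invariants} on $\Sigma$ is a triple $(c,\lambda,Y)$. Here $c$ is a multicurve, $\lambda$ is a union of minimal laminations each of which fills a component of $\Sigma\setminus c$, and $Y$ is a marked conformal structure of finite type on the remaining components. Such a triple can be read off from a correspondence. We use the conjugacy between $A$ and $\beta$ to regard $\mathbb S^1$ as the circle at infinity of $\Sigma$.

\begin{thmx}[Ending lamination theorem for correspondences]\label{thmB}
For each $R\in\overline{\fB(P)}$, the map $\psi_R$ extends continuously to $\mathbb S^1$, and there is a unique system of end invariants $(c,\lambda,Y)$ such that
\begin{enumerate}
\item the identifications made by $\psi_R$ on $\mathbb S^1$ form the closed equivalence relation generated by the lifts of $c$ and of the leaves of $\lambda$, and
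\item $Y$ is the quotient of $\Ch\setminus\overline{U_R}$ by $F_R$.
\end{enumerate}
Two points of $\overline{\fB(P)}$ with the same end invariants are equal, and every system of end invariants occurs.
\end{thmx}

\subsection*{Limit sets and the topology of the slice}
The last theorem answers the third part of Question~\ref{qn}, and gives information on the continuity of the bijection.

\begin{thmx}[Limit sets and continuity]\label{thmC}\leavevmode
\begin{enumerate}
\item For every $R\in\overline{\fB(P)}$, the limit set of $\mathfrak C_R$ is locally connected and carries no invariant line field.
\item If $G_n\to G$ in $\overline{\cB}$, then every accumulation point of $R_{G_n}$ equals $R_{G'}$ for a quasiconformal deformation $G'$ of $G$ supported on $\Omega^+$. If the convergence is strong, then $R_{G_n}\to R_G$.
\item For the four times punctured sphere, $G\mapsto R_G$ is a homeomorphism, and $\overline{\fB(P)}$ is a closed disk.
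\end{enumerate}
\end{thmx}

\subsection*{A degenerate Beltrami equation}
The cusps of $\Sigma$ are parabolic points for $A$ and repelling points for $\beta$. So the map $\Phi$ cannot be quasiconformal. The David surgery used in \cite{MM25} does not help either, since it turns repelling points into parabolic ones and we need the reverse. The unbounded part of the dilatation can, however, be confined to very deep horodisks in $\Delta$.

Our main technical result, Theorem~\ref{apriori_thm}, says that the solutions of the resulting Beltrami equation look almost like M\"obius maps from every thick point of the convex hull. The bound is uniform in $G$ and independent of the size of the dilatation. It does not come from the horodisks having small area, since their total visual area need not be small from points deep in a degenerate end. The reason is that the Beltrami coefficient fails to be invariant under a group element only along one path of tiles, and the horodisks along any one path are negligible. Rescaled limits of the solutions are therefore equivariant, and rigidity forces them to be conformal.

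\subsection*{Relation to earlier work}
The boundary groups that can be mated through a Bowen--Series map form only finitely many quasiconformal classes \cite[\S7]{MM23}. Bullett and Ha\"{\i}ssinsky \cite{BH07} reached cusps in a different family by pinching. For the four times punctured sphere, \cite{LMM25} shows that the closures $\overline{\fB(P)}$ are homeomorphic to one another. That paper also announces a treatment of the geometrically finite boundary points.

The closest earlier result is \cite[Theorem~D]{LMM26}, where Bers boundary groups of \emph{cocompact} lattices are mated with polynomials by quasiconformal surgery. Those matings are transcendental, and it is left open there whether they exhaust the boundary.

Our use of geometric limits to improve a distortion bound follows McMullen \cite{McM96}. The covering arguments are modeled on those of Heinonen--Koskela \cite{HK95} and on Schramm's transboundary extremal length \cite{Sch95}. We use the classification of Kleinian surface groups, and do not reprove it. We do not treat the orbifolds with cone points that are also allowed in \cite{MM25}.

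\smallskip
\noindent\textbf{Notation and convention.}
\begin{itemize}
\item $\D^*=\Ch\setminus\overline\D$. For a ball $B$, the concentric ball with $5$ times the radius is $5B$.
\item $d_x$ is the visual metric on $\Ch$ from a point $x\in\mathbb H^3$. The base point $o$ is chosen so that $d_o$ is the spherical metric.
\item The \emph{hull} of a group is the convex hull of its limit set.
\item In estimates, $C$ and $c$ are positive constants that depend only on $p$ unless stated otherwise. They may change from line to line.
\end{itemize}

\section{The two Bers slices}\label{slices_sec}

We begin by fixing the combinatorial setting and collecting the results on groups and on correspondences that will be used.

\subsection{Tiles and cusps}
Let $\Pi\subset\D^*$ be the ideal polygon containing $\infty$ with vertices at the $p$-th roots of unity. Let $g_s$ be the reflection in its $s$-th side followed by complex conjugation. These maps pair the sides of $\Pi$ and generate $\Gamma_0$. The Bowen--Series map $A$ acts as $g_s$ on the region cut off by the $s$-th side. On $\mathbb S^1$ it is a covering of degree $d$, topologically conjugate to $z^d$.

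The \emph{tiles} $\gamma\Pi$ are the vertices of a tree, two tiles being adjacent if they share a side. The \emph{generation} of a tile is its distance from $\Pi$. A \emph{cusp} is an ideal vertex $v$ of a tile, and the \emph{fan} of $v$ is the bi-infinite path of tiles with vertex $v$. For a finite geodesic path $\sigma$ in the tree, we write $v\in\sigma$ if $v$ is a vertex of a tile of $\sigma$. We also write $v$ for the corresponding parabolic fixed point of a group $G\in\overline{\cB}$.

\subsection{Boundary groups}
The space $\overline{\cB}$ is compact. A sequence in it converges \emph{strongly} to $G$ if it converges to $G$ and its geometric limit is also $G$. The following facts hold for every $G\in\overline{\cB}$.
\begin{itemize}
\item[(K1)] The limit set has zero area \cite{Bon86,Can93}. The components of $\Omega^+$ are Jordan domains whose diameters tend to zero, and $\Omega^+/G$ is a finite union of surfaces of finite type \cite{Ber70,Mas70,Mas74}.
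\item[(K2)] There is a constant $L=L(p)$ such that each point of the hull is moved at most $L$ by some nontrivial element of $G$. Far from the boundary of the hull this is \cite[Theorem~0.1]{Bow13}. Near the boundary it holds because the boundary of the convex core is incompressible and has bounded area.
\item[(K3)] $G$ is a strong limit of groups in $\cB$. Indeed, $G$ is a limit of quasi-Fuchsian groups \cite{BCM12}, hence a type-preserving limit of geometrically finite groups \cite{BBES03}, and such limits are strong \cite{AC00}. Geometrically finite groups are in turn strong limits of quasi-Fuchsian ones \cite{Abi77}. A small quasiconformal deformation restores the structure of $\Delta/G$.
\item[(K4)] Let $c$ be the multicurve of accidental parabolics, $\lambda$ the union of the ending laminations, and $Y=\Omega^+/G$. The map $\phi$ extends continuously to $\mathbb S^1$. Its identifications form the closed equivalence relation generated by the lifts of $c$ and of the leaves of $\lambda$, and they determine $c$ and $\lambda$ \cite{Mj14,Mj17}. The triple $(c,\lambda,Y)$ determines $G$ \cite{Min10,BCM12}, and every system of end invariants occurs \cite{Ohs90}.
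\end{itemize}

We also use McMullen's rigidity theorem \cite[Theorem~2.9]{McM96}: a torsion-free Kleinian group, finitely generated or not, whose injectivity radius is bounded above on its convex core has no invariant line field on its limit set.

\subsection{Correspondences}\label{corr_subsec}
Normalize $\beta$ so that $\infty$ is its attracting fixed point, and $1$ is the fixed point corresponding to the external ray of $P$ at angle $0$. For $\Gamma\in\mathrm{Teich}(\Sigma)$, the construction in \cite[\S\S3--5]{MM25} provides the following.
\begin{itemize}
\item[(F1)] A conformally removable Jordan curve with complementary components $T$ and $U$, and conformal maps $X:\D\to T$ and $\psi:\D^*\to U$. On $\mathbb S^1$, the map $X^{-1}\circ\psi$ is the conjugacy from $\beta$ to the Bowen--Series map of $\Gamma$ that respects the marked fixed points.
\item[(F2)] A rational map $R$ of degree $p$, univalent on a Jordan domain $\mathfrak D$ that $\eta$ maps to its exterior, with $U\subset R(\mathfrak D)$ and $R\circ\eta\circ(R|_{\mathfrak D})^{-1}=\psi\circ\beta\circ\psi^{-1}$ on $U$.
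\item[(F3)] The critical values of $R$ are the $\psi$-images of the critical values of $\beta$ in $\D^*$, and the $p$ points of $\partial U$ that correspond to the vertices of $\Pi$. The points $\pm1\in\partial\mathfrak D$ lie over the two vertices $\pm1$.
\item[(F4)] On $\overline T$, the $p$ branches of $F_R$ are the maps $X\circ g\circ X^{-1}$, where $g$ runs over the side-pairings of $\Gamma$.
\end{itemize}
For (F4), recall that $R^{-1}(T)$ has $p$ components, each mapped conformally onto $T$. Each resulting branch of $F_R$ agrees with a side-pairing near one side of the fundamental polygon, and hence on all of $T$.

We normalize so that $\psi(z)=z+O(1/z)$, $\infty\in\mathfrak D$, $R(\infty)=\infty$ and $R(1)=\psi(1)$. This determines $R$, and $\fB(P)$ is the set of these maps. For $P=z^d$ it is the slice of \cite[\S7]{MM25}, up to a fixed linear change of coordinates.

\section{A degenerate Beltrami equation}\label{beltrami_sec}

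In this section we extend the conjugacy between $A$ and $z^d$ to the disk, in such a way that its dilatation is unbounded only deep in the cusps.

Fix $\epsilon_0>0$, less than half the Margulis constant, such that every nontrivial element of every $G\in\overline{\cB}$ moves $o$ by at least $\epsilon_0$. Such an $\epsilon_0$ exists because $\phi(\Pi)$ contains a fixed neighborhood of $\infty$. Put $\kappa=2\sinh(\epsilon_0/2)$; we may assume that $\kappa<1$.

At a vertex $v$ of $\Pi$, let $w$ be the M\"obius map from $\D^*$ to the upper half-plane for which $w(v)=\infty$, the stabilizer of $v$ is generated by $w\mapsto w+\kappa$, and the corner of $\Pi$ is a strip $|\re w|\leq a$. For any other cusp $v$, let $\gamma_v\Pi$ be the tile of the fan of $v$ closest to $\Pi$, and transport the coordinate from $\gamma_v^{-1}v$ by $\gamma_v$. In these coordinates we set
$$
\xi=\max(|\re w|,a)+\im w.
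$$

\begin{lemma}\label{H_lem}
There are a homeomorphism $H$ of $\overline{\D^*}$ fixing $\infty$ and $1$, with Beltrami coefficient $\mu_H$, and a constant $y_0$, such that the following hold.
\begin{enumerate}
\item $H\circ A=H^d$ on $\mathbb S^1$ and on all tiles of generation at least two.
\item For each $y$, the map $H$ is quasiconformal off the union of the horodisks $\{\im w>y\}$.
\item On the horodisk $\{\im w\geq y_0\}$ at a cusp $v$, the coefficient $\mu_H$ is the push-forward by $\gamma_v$ of its restriction to the horodisk at $\gamma_v^{-1}v$.
\item For all $t\in[0,1]$ and all large $r$, the Dirichlet integral of $\log\xi$ over $\{\im w\geq y_0,\ r\leq\xi\leq2r\}$, with respect to the conformal structure $t\mu_H$, is at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $z=e^{-2\pi iu}$, so that $z^d$ becomes $u\mapsto du$ on the upper half-plane. Let $\Pi'$ be the region above the semicircles with diameters $[j/p,(j+1)/p]$, together with $\infty$. The successive preimages of these semicircles cut the rest of $\D^*$ into ideal $p$-gons, arranged in the same tree as the tiles. The map $H$ will take each tile to the corresponding polygon.

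Put $b=\frac12\log d$. At a vertex of $\Pi$, use the coordinate $x+iy=(b/a)w$. The corner of $\Pi$ is then $|x|\leq b$. For $\pm x\geq b$, the map $A$ acts by $x\mapsto x\mp2b$, with values in the coordinate at the image vertex. At the corresponding vertex $u_0$ of $\Pi'$, use the coordinate $\zeta=\log(-1/(u-u_0))$, with $0<\im\zeta<\pi$. Here $z^d$ acts by $\zeta\mapsto\zeta-2b$. For large $y$, put $\theta(y)=\arccos(pe^{-b-y})$ and define
$$
\re H=\max(|x|,b)+y,\qquad
\im H=\begin{cases}
\theta(y),&x\geq b,\\
\frac\pi2-\frac xb\big(\frac\pi2-\theta(y)\big),&|x|\leq b,\\
\pi-\theta(y),&x\leq-b.
\end{cases}
$$
This is an orientation-preserving embedding, with bounded dilatation wherever $y$ is bounded. It takes the corner of $\Pi$ to the corner of $\Pi'$, and it conjugates $A$ to $z^d$ for $|x|\geq3b$.

Extend $H$ piecewise smoothly over the rest of $\Pi$. On a tile of generation one, $H$ is now defined on the inner side and in the two corners at vertices of $\Pi$. Define it on the other sides and in the other corners by the equation $H\circ A=H^d$, and extend it piecewise smoothly over the remaining compact part. On the later generations, define $H$ by the same equation. The result agrees with the formula above on the whole horodisk. It extends to $\mathbb S^1$ as the conjugacy, since in both tilings the regions cut off by sides of high generation have small diameter.

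Part (1) holds by construction. So does (3), because the first iterate of $A$ that takes $\gamma_v\Pi$ to $\Pi$ equals $\gamma_v^{-1}$ on the whole horodisk at $v$. Away from the horodisks, $\mu_H$ is pulled back from finitely many compact pieces, which gives (2).

For $t=0$, part (4) holds since $\xi$ is Lipschitz and comparable to $|w|$. For $t=1$, it holds since $\xi$ is a constant multiple of $\re\zeta$ on a half-strip. Finally, the energy density of a real function $f$ is a constant times $|f_{\bar w}-t\mu_Hf_w|^2/(1-t^2|\mu_H|^2)$. This is at most twice the sum of its values at $t=0$ and $t=1$.
\end{proof}

Let $M\geq y_0$ be a large parameter and let $G\in\overline{\cB}$. The \emph{deep horodisk} at $v$ is
$$
D_v=\phi(\{\im w\geq M+1\})\cup\{v\}.
$$
Let $\mu$ equal $\phi_*\mu_H$ on the deep horodisks and zero elsewhere. For $0\leq t<1$, let $h_t$ be the quasiconformal map of $\Ch$ with Beltrami coefficient $t\mu$. It is defined up to post-composition with a M\"obius map.

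\begin{definition}
A \emph{solution} for $G$ is either one of the maps $h_t$, or a homeomorphism that is a uniform limit of such maps along a sequence $t\to1$.
\end{definition}

Let $\sigma_\gamma$ be the path from $\Pi$ to $\gamma^{-1}\Pi$. If $v\notin\sigma_\gamma$, then these two tiles have the same closest tile in the fan of $v$, so $\rho(\gamma)^*\mu=\mu$ on $D_v$ by Lemma~\ref{H_lem}(3). Hence every solution $h$ has the following two properties.
\begin{itemize}
\item[(S1)] $h$ is conformal off $\Lambda\cup\bigcup_vD_v$.
\item[(S2)] $h\circ\rho(\gamma)\circ h^{-1}$ is conformal off $h\big(\bigcup_{v\in\sigma_\gamma}D_v\big)$.
\end{itemize}

\section{A priori bounds}\label{apriori_sec}

The goal of this section is to control the solutions, uniformly in $G$ and $t$, once $M$ is large.

\subsection{Admissible points and the defect}
Fix $r_0$ such that $o$ lies within $r_0-1$ of the hull of every $G\in\overline{\cB}$. A point $x\in\mathbb H^3$ is \emph{admissible} for $G$ if it lies within $r_0$ of the hull and every nontrivial element of $G$ moves it by at least $\epsilon_0$. The set of admissible points is $G$-invariant.

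The ray from an admissible point to a point $z\in\Lambda$ stays within $r_0$ of the hull. By the Margulis lemma, for all but countably many $z$ this ray contains admissible points arbitrarily far out.

\begin{lemma}\label{geom_lem}
Let $G_n$ be conjugates of groups in $\overline{\cB}$ for which $o$ is admissible. A subsequence converges geometrically to a Kleinian group $G_\infty$. Along it $\Lambda(G_n)\to\Lambda(G_\infty)$, and $G_\infty$ has no invariant line field on its limit set.
\end{lemma}

\begin{proof}
Pass to a subsequence along which the groups converge, and the limit sets converge to a nondegenerate continuum $\Lambda_\infty$. By (K2), each point in the convex hull of $\Lambda_\infty$ is moved at most $L$ by a nontrivial element of $G_\infty$. Hence $\Lambda_\infty\subset\Lambda(G_\infty)$. Equality holds because $\Lambda_\infty$ is closed and invariant. Now apply McMullen's theorem.
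\end{proof}

At a cusp $v$, choose the M\"obius coordinate $W$ on $\Ch$ in which $v=\infty$, the stabilizer of $v$ is generated by $W\mapsto W+\kappa$, and $W\circ\phi-w\to0$ as $\im w\to\infty$. We call $W$ the \emph{chart at $v$}. The function $e^{2\pi iW/\kappa}$ is a normalized univalent function of $e^{2\pi iw/\kappa}\in\D$. So Koebe's theorems give
$$
\Lambda\subset\{\im W\leq1\}\cup\{\infty\},\qquad |W\circ\phi-w|\leq1\quad\text{for }\im w\geq1.
$$
In particular, $D_v$ lies between the half-planes $\{\im W\geq M+2\}$ and $\{\im W\geq M\}$.

Write points of $\mathbb H^3$ as $(W,\ell)$, where $\ell$ is the height. The \emph{cusp horoball} $\{\ell>1\}$ is a component of the thin part. Thus admissible points have $\ell\leq1$, and a point of height $1$ within $r_0$ of the hull is admissible. If $x=(W_0,\ell)$ lies within $r_0$ of the hull and $\ell\leq2$, then $\im W_0\leq C$. With $\varrho=M-\im W_0$, we get
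\begin{equation}\label{small_eqn}
c\,\ell/\varrho\leq\diam_xD_v\leq C\ell/\varrho\leq C/M.
\end{equation}
For admissible $x$, put
$$
B_v(x)=\{|W-W_0|>\varrho/2\}\cup\{\infty\}.
$$
This is a $d_x$-ball centered at $v$. It contains $D_v$ and has comparable diameter. Moreover, $\rho(\gamma)B_v(x)=B_{\gamma v}(\rho(\gamma)x)$.

\begin{definition}
The \emph{defect} of a solution $h$ at an admissible point $x$ is
$$
\df_x(h)=\inf_m\Big[\sup_{z\in\Ch}d_x\big(m(h(z)),z\big)+\sup_\sigma\area_x m\Big(h\Big(\bigcup_{v\in\sigma}B_v(x)\Big)\Big)\Big].
$$
Here $m$ runs over M\"obius maps and $\sigma$ over finite geodesic paths of tiles. We put $\df(h)=\sup_x\df_x(h)$.
\end{definition}

\begin{theorem}\label{apriori_thm}
For every $\delta>0$ and all sufficiently large $M$, every solution $h$ for every $G\in\overline{\cB}$ satisfies $\df(h)\leq\delta$.
\end{theorem}

We will show that a small defect is automatically much smaller, and then use continuity in $t$. Until the proof is complete, $\delta_0$ is a small constant and $M$ exceeds a large constant, both depending only on $p$, and $h$ is a solution with $\df(h)<\delta_0$.

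To \emph{normalize $h$ at $x$} is to replace it by $m\circ h$, where $m$ nearly realizes the infimum, and to measure diameters and areas with $d_x$. A different choice of $m$ changes them by a factor of at most $2$. We will often use the fact that a M\"obius map taking a disk into a hemisphere has bounded distortion on a concentric disk of definitely smaller radius.

\subsection{Good balls}
Let $h$ be normalized at $x$. Call a ball $B$ \emph{good} if
$$
\diam h(5B)^2\leq C_1\area h(B),
$$
where $C_1$ is a large constant depending only on $p$. Call a ball centered at $z\in\Lambda$ \emph{admissible} if its radius is at most $1/100$ and the plane spanned by its boundary crosses the ray from $x$ to $z$ at an admissible point.

\begin{lemma}\label{good_lem}
Admissible balls are good, and their images have bounded eccentricity. All sufficiently small balls centered at a point outside $\Lambda\cup\bigcup_vD_v$ are good.
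\end{lemma}

\begin{proof}
Let $B$ be admissible. Choose the coordinate in which its center is $0$, its admissible point is $(0,1)$, and $B=\D$. For some M\"obius map $m$, the map $m\circ h$ is $\delta_0$-close to the identity as seen from $(0,1)$. Therefore
$$
\tfrac12\D\subset m(h(B)),\qquad m(h(5B))\subset6\D,\qquad 9\D\subset m(h(10B)).
$$
Since $h(10B)$ lies in a hemisphere, $m^{-1}$ has bounded distortion on $6\D$. This proves the first assertion. The second follows from (S1).
\end{proof}

The next lemma shows that a deep horodisk is enclosed in a good ball, however large the dilatation inside it.

\begin{lemma}\label{cusp_lem}
There is a constant $r_1$ with the following property. Let $x=(W_0,\ell)$ in the chart at $v$, and put
$$
Q=\{|W-W_0-r_1|<1\},\qquad Q^+=\{|W-W_0-r_1|<3\}.
$$
\begin{enumerate}
\item $B_v(x)$ is good, and $\area h(B_v(x))\leq CM^{-c}\area h(Q)$.
\item Each unit disk $E\subset\{\im W\leq5,\ |W-W_0|>r_1\}$ satisfies $\diam h(E)^2\leq C\area h(E)$.
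\item For measurable $E\subset Q^+$, the ratio $\area h(E)/\area h(Q)$ changes by a factor of at most $C$ if $h$ is normalized at the admissible point $x^+=(W_0,1)$ instead of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde h$ be $h$, written in the chart and post-composed with a M\"obius map so as to fix $\infty$. Fix a small number $\epsilon$. We claim that for each $W_1$ with $\im W_1\leq3M/4$ there is a complex affine map $\alpha$ such that
\begin{equation}\label{affine_eqn}
|\tilde h-\alpha|\leq\epsilon|\alpha'|\quad\text{on }B(W_1,10).
\end{equation}

Choose a constant $N$ much larger than $1/\epsilon$. For a cusp $u\neq v$, the point of height $1$ above $u$ is admissible, so \eqref{small_eqn} shows that $D_u$ has Euclidean diameter at most $1$. Hence if $W_1$ is farther than $N$ from $\Lambda$, then $\tilde h$ is univalent on $B(W_1,N-1)$, and Koebe's theorem gives \eqref{affine_eqn}.

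Otherwise choose $W_2\in\Lambda$ within $N$ of $W_1$. As seen from the admissible point $(W_2,1)$, some $m\circ\tilde h$ is $\delta_0$-close to the identity. Then $m(\infty)$ is $\delta_0$-close to $\infty$, so at the cost of doubling the error we may take $m$ to be affine. The Euclidean error on $B(W_2,2N)$ is at most $CN^2\delta_0$. This gives \eqref{affine_eqn} if $\delta_0$ is small.

Triangulate the half-plane $\{\im W\leq3M/4\}$ by unit equilateral triangles. Let $f$ be affine on each triangle and agree with $\tilde h$ at the vertices. By \eqref{affine_eqn}, away from the boundary line $f$ is $2$-quasiregular and injective on each $B(W,8)$, and
$$
f(W)\in\tilde h(B(W,1)),\qquad\tilde h(W)\in f(B(W,1)).
$$
If $f(W)=f(W')$, then injectivity of $\tilde h$ gives $|W-W'|<2$, and so $W=W'$. Thus $f$ is a $2$-quasiconformal embedding of $B(W_0,0.7\varrho)$, and it is uniformly quasisymmetric on $B(W_0,0.65\varrho)$.

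Put $E(r)=\{|W-W_0|>r\}\cup\{\infty\}$ and $s(r)=\diam f(B(W_0,r))$. Use the coordinate $\zeta=1/(\tilde h-f(W_0))$ in the target. For $4\leq r\leq0.6\varrho$, the image of $E(r)$ lies between the disks about $0$ of radii $c/s(r)$ and $C/s(r)$. In this range we also have
$$
c\,(r'/r)^c\leq s(r')/s(r)\leq C\,(r'/r)^C\qquad(r\leq r').
$$
With $h$ normalized at either $x$ or $x^+$, the set $h(E(100))$ lies in a hemisphere. So for a suitable $r_1$, the change from $\zeta$ to the normalized sphere has bounded distortion on the image of $E(r_1/2)$.

This proves (3), and it allows us to check (1) and (2) in the coordinate $\zeta$. There (2) follows from \eqref{affine_eqn}. Part (1) holds because $B_v(x)=E(\varrho/2)$, $5B_v(x)\subset E(\varrho/20)$, and the image of $Q$ has area comparable to $s(r_1)^{-2}$.
\end{proof}

\begin{lemma}\label{la_lem}
There is a constant $C_2$ with the following property. Let $s\leq1/10$, and suppose that every $D_v$ meeting $B(z,3s)$ has diameter at most $s/C_2$. Then
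$$
\diam h(B(z,s))^2\leq C\area h\big(B(z,3s)\setminus B(z,s/2)\big).
$$
\end{lemma}

\begin{proof}
By Lemmas~\ref{good_lem} and~\ref{cusp_lem}, the good balls of radius at most $s/100$ cover the annulus $\{s\leq d_x(\cdot,z)\leq2s\}$, apart from a countable set. Among those that meet the annulus, choose disjoint balls $B_j$, of radii $s_j$, such that the balls $5B_j$ still cover it up to that set.

For almost every $r\in[s,2s]$, the circle $\partial B(z,r)$ is covered by the $5B_j$. Its image then has diameter at most the sum of $\diam h(5B_j)$ over the balls that it meets. The average of this sum over $r$ is at most
$$
\frac{10}{s}\sum_js_j\diam h(5B_j)\leq\frac Cs\Big(\sum_js_j^2\Big)^{1/2}\Big(\sum_j\area h(B_j)\Big)^{1/2}.
$$
The $B_j$ are disjoint and lie in $B(z,3s)\setminus B(z,s/2)$, so $\sum s_j^2\leq Cs^2$. Finally, $h(B(z,r))$ lies in a hemisphere, so its diameter is comparable to that of its boundary.
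\end{proof}

\subsection{Approximate equivariance}
In the next lemma the groups and the parameter $M$ may both vary with $n$.

\begin{lemma}\label{equi_lem}
Let $h_n$ be solutions for $G_n$ with $\df(h_n)<\delta_0$, normalized at admissible points $x_n$. Conjugate so that $x_n=o$. Suppose that
\begin{itemize}
\item $h_n$ converges uniformly to a homeomorphism $h_\infty$,
\item $\rho_n(\gamma_n)$ converges to a M\"obius map $g$, and
\item the area term in the defect tends to zero at $x_n$ and at $\rho_n(\gamma_n)x_n$.
\end{itemize}
Put $f_n=h_n\circ\rho_n(\gamma_n)\circ h_n^{-1}$. Then $f=h_\infty\circ g\circ h_\infty^{-1}$ is a M\"obius map. Moreover, there are sets $S_n$ with $\area S_n\to0$ such that $f_n$ is conformal off $S_n$, and $f_n'\cdot\mathbf 1_{\Ch\setminus S_n}\to f'$ locally in $L^2$ away from the pole of $f$.
\end{lemma}

\begin{proof}
From the finitely many balls $B_v(x_n)$ with $v\in\sigma_{\gamma_n}$, choose disjoint ones $B_j$ such that the $5B_j$ cover them all. Let $S_{n,j}$ be the closure of $h_n(5B_j)$, and let $S_n=\bigcup_jS_{n,j}$. By (S2), $f_n$ is conformal off $S_n$. As the $B_j$ are good and disjoint, $\sum_j(\diam S_{n,j})^2\to0$.

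The balls $\rho_n(\gamma_n)B_j$ are disjoint balls of the same kind for the point $\rho_n(\gamma_n)x_n$ and the path $\gamma_n\sigma_{\gamma_n}$. Since $h_\infty$ is a homeomorphism, the normalizations of $h_n$ at the two points differ by a bounded sequence of M\"obius maps. Hence also $\sum_j(\diam f_n(S_{n,j}))^2\to0$.

Work on a closed square $J$ on which $f$ is finite, and put $u_n=f_n'\cdot\mathbf 1_{J\setminus S_n}$. Then
\begin{equation}\label{norm_eqn}
\limsup_n\int_J|u_n|^2\leq\area f(J).
\end{equation}
Let $u$ be a weak limit of $u_n$. Let $S_n'$ be the union of the convex hulls of the sets $S_{n,j}$ that meet $J$; its area tends to zero.

Traverse a horizontal segment $[z_1,z_2]\subset J$. Whenever it meets some $S_{n,j}$, jump to its last point in that set. The skipped intervals lie in $S_n'$, so
$$
\Big|f_n(z_2)-f_n(z_1)-\int_{z_1}^{z_2}u_n\Big|\leq\sum_{S_{n,j}\cap[z_1,z_2]\neq\emptyset}\diam f_n(S_{n,j})+\int_{[z_1,z_2]\cap S_n'}|u_n|.
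$$
Integrate over parallel segments. The right side contributes at most
$$
\sum_j\diam S_{n,j}\cdot\diam f_n(S_{n,j})+\int_{J\cap S_n'}|u_n|,
$$
and this tends to zero by the Cauchy--Schwarz inequality. So the horizontal distributional derivative of $f$ is $u$. In the same way, the vertical derivative is $iu$.

By Weyl's lemma, $f$ is holomorphic and $f'=u$. Now the right side of \eqref{norm_eqn} equals $\int_J|u|^2$, so the convergence is strong.
\end{proof}

We can now show that the horodisks along a path are negligible. The idea is to assign to each of them a much larger region that branches off the path at that cusp.

\begin{lemma}\label{path_lem}
There is a constant $\delta_1\leq\delta_0$ with the following property. Suppose that $h=h_t$, and that either $\df(h)<\delta_1$ or $t=0$. Let $h$ be normalized at an admissible point $x$. Then for every path $\sigma$,
$$
\sum_{v\in\sigma}\area h(B_v(x))\leq CM^{-c}.
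$$
\end{lemma}

\begin{proof}
Choose a measurable fundamental domain $\mathcal P$ for $G$ on its domain of discontinuity, and attach the set $\rho(\gamma)\mathcal P$ to the tile $\gamma\Pi$. By (K1), and since $h$ is quasiconformal, the $h$-images of these sets partition the sphere up to a null set.

For $v\in\sigma$, let $E_v$ be the union of the sets attached to those tiles whose closest tile in $\sigma$ has $v$ as a vertex. Each point lies in at most $p$ of the sets $E_v$. By Lemma~\ref{cusp_lem}(1), it is therefore enough to prove that
\begin{equation}\label{channel_eqn}
\area h(E_v\cap Q^+)\geq c\area h(Q).
\end{equation}
By Lemma~\ref{cusp_lem}(3), we may normalize $h$ at $x^+$. Then $\area h(Q)\geq c$.

For a tile $\tau$ in the fan of $v$, define the \emph{channel} of $\tau$ to be the union of the sets attached to those tiles whose closest tile in the fan is $\tau$. The translation $g:W\mapsto W+\kappa$ generates a group that permutes the channels freely. The path $\sigma$ meets the fan in a subpath. Up to a null set, the complement of $E_v$ lies in the channels $\mathcal C'$ and $\mathcal C''$ of the two ends of this subpath.

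If $h(E_v)$ covers half the area of $h(Q)$, we are done. Otherwise one of the two channels, say $\mathcal C'$, has $\area h(\mathcal C'\cap Q)\geq\frac14\area h(Q)$. Choose $j\in\{1,2\}$ with $g^j\mathcal C'\neq\mathcal C''$. Then $g^j(\mathcal C'\cap Q)\subset E_v\cap Q^+$.

It remains to see that $h\circ g^j\circ h^{-1}$ takes a subset of $h(Q)$ of definite area to a set of definite area. If $t=0$ this is clear, since $h$ is a M\"obius map. (The lemmas used so far involve only the first term of the defect, which then vanishes.) In the other case, suppose that it fails along a sequence with $\df(h_n)\to0$. Then $h_n\to\mathrm{id}$. By Lemma~\ref{equi_lem}, the derivatives of $h_n\circ g^j\circ h_n^{-1}$ converge in $L^2$ to that of $g^j$, off sets of vanishing area. This is a contradiction, so \eqref{channel_eqn} holds for a suitable $\delta_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{apriori_thm}]
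We may assume that $\delta<\delta_1/2$. It suffices to treat the maps $h_t$, because the bound passes to their limits. We first show that for large $M$,
\begin{equation}\label{improve_eqn}
\df(h_t)<\delta_1\quad\Longrightarrow\quad\df(h_t)\leq\delta.
\end{equation}

Suppose not. Then there are $M_n\to\infty$, groups $G_n$, quasiconformal solutions $h_n$ with $\df(h_n)<\delta_1$, and admissible points $x_n$ with $\df_{x_n}(h_n)>\delta$. Normalize $h_n$ at $x_n$, and conjugate so that $x_n=o$. By Lemma~\ref{path_lem}, the area term in the defect tends to zero uniformly.

By \eqref{small_eqn}, Lemma~\ref{la_lem} applies at every point and at all scales $C/M_n\leq s\leq1/10$. Among $N$ disjoint concentric annuli, one has an image of area at most $4\pi/N$. So the $h_n$ are equicontinuous, and a subsequence converges uniformly to a continuous map $h_\infty$ of degree one. Let $\nu$ be a weak limit of the measures $E\mapsto\area h_n(E)$. For all $z$ and all $s\leq1/10$, we obtain
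$$
\diam h_\infty(B(z,s))^2\leq C\nu\big(\overline{B(z,3s)}\big),\qquad
\diam h_\infty(B(z,s))^2\leq C\area h_\infty\big(\overline{B(z,3s)}\big).
$$
By the first inequality, the mollifications of $h_\infty$ have bounded Dirichlet integrals, so $h_\infty\in W^{1,2}$. The same inequality and Stepanov's theorem show that $h_\infty$ is differentiable almost everywhere. Its Jacobian $J$ is nonnegative, since $h_\infty$ is a limit of orientation-preserving homeomorphisms. The second inequality now gives $\|Dh_\infty\|^2\leq CJ$ almost everywhere. Thus $h_\infty$ is quasiregular of degree one, that is, quasiconformal.

Let $G_\infty$ be a geometric limit, as in Lemma~\ref{geom_lem}. The deep horodisks shrink to the limit set, so (S1) shows that $h_\infty$ is conformal off $\Lambda(G_\infty)$. By Lemma~\ref{equi_lem}, its Beltrami coefficient is $G_\infty$-invariant. By Lemma~\ref{geom_lem}, this coefficient vanishes. So $h_\infty$ is a M\"obius map, and $\df_{x_n}(h_n)\to0$. This contradiction proves \eqref{improve_eqn}.

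By Lemma~\ref{path_lem}, $\df(h_0)\leq CM^{-c}\leq\delta$. If $t'$ is close to $t$, then $h_{t'}\circ h_t^{-1}$ is $K$-quasiconformal with $K$ close to $1$, uniformly for $t$ in compact subsets of $[0,1)$. In any visual metric, such a map can be post-composed with a M\"obius map so as to be close to the identity and to change the areas of all sets by a small amount. Hence $\df(h_{t'})\leq\df(h_t)+o(1)$. Together with \eqref{improve_eqn}, this gives $\df(h_t)\leq\delta$ for all $t<1$.
\end{proof}

\subsection{Line fields}
The same estimates give an analog of Sullivan's theorem.

\begin{proposition}\label{line_prop}
Let $M$ be sufficiently large, and let $h$ be a solution for $G\in\overline{\cB}$. Then no measurable line field on a subset of $h(\Lambda)$ of positive area is invariant under all the maps $h\circ\rho(\gamma)\circ h^{-1}$.
\end{proposition}

\begin{proof}
Suppose that there are such line fields $\mathcal L_n$, for solutions $h_n$ with $M_n\to\infty$. By Theorem~\ref{apriori_thm}, $\df(h_n)\to0$. Choose $z_n\in\Lambda(G_n)$ so that the ray to $z_n$ has admissible points arbitrarily far out, and so that $h_n(z_n)$ is a point of density and of approximate continuity of $\mathcal L_n$.

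Normalize $h_n$ at an admissible point $x_n$ on this ray, and conjugate so that $x_n=o$ and $z_n=0$. Choose $\varrho_n\to\infty$ with $\varrho_n^2\df(h_n)\to0$. The inverse of the normalizing map takes $\{|z|<\varrho_n\}$ to a round disk containing $h_n(z_n)$, which shrinks as $x_n$ moves out along the ray. This inverse is almost affine on $\{|z|<\sqrt{\varrho_n}\}$. So if the $x_n$ are far enough out, then after rotations the transported line fields converge in measure to the horizontal line field on $\C$.

Since $h_n\to\mathrm{id}$, it follows that $\Lambda(G_n)\to\Ch$. By Lemma~\ref{equi_lem}, every element of a geometric limit $G_\infty$ preserves the horizontal line field. This contradicts Lemma~\ref{geom_lem}.
\end{proof}

From now on, $M$ is fixed so large that Proposition~\ref{line_prop} holds, and that all solutions have defect less than $\delta_0/2$.

\section{Limits of solutions}\label{limits_sec}

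We now let $t\to1$ and let the group vary. If the convergence of the groups is not strong, then deep horodisks of definite size may accumulate in $\Omega^+$, and we make no claim of equicontinuity there.

\begin{proposition}\label{limit_prop}
Let $G_n\to G$ in $\overline{\cB}$, and let $h_n$ be a solution for $G_n$, normalized at $o$. After passing to a subsequence, the following hold.
\begin{enumerate}
\item The sequence $h_n$ is equicontinuous at each point of $\overline\Delta$. If $G_n\to G$ strongly, it is equicontinuous everywhere.
\item The inverses $h_n^{-1}$ converge uniformly to a continuous map $\pi$.
\end{enumerate}
In particular, $\pi$ has connected fibers, and its fiber over each point of $\overline\Delta$ is a single point.
\end{proposition}

\begin{proof}
By approximation, we may assume that each $h_n$ is one of the quasiconformal solutions. Pass to a subsequence so that $G_n$ has a geometric limit $G_\infty$, and the cusp horoballs of $G_n$ converge to a family of disjoint horoballs. Put $\Lambda_\infty=\Lambda(G_\infty)=\lim\Lambda(G_n)$. This set contains $\Lambda$ and misses $\Delta$, and it equals $\Lambda$ if the convergence is strong. So the following three cases prove (1).

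\smallskip
\noindent\textbf{Case 1: $z\notin\Lambda_\infty$.}
As in \eqref{small_eqn}, each horodisk $\phi_n(\{\im w\geq y\})$ has diameter at most $C/y$, and it touches $\Lambda(G_n)$. So for large $y$ these horodisks miss a fixed neighborhood of $z$. By Lemma~\ref{H_lem}(2), the $h_n$ are uniformly quasiconformal on this neighborhood, and hence equicontinuous at $z$.

\smallskip
\noindent\textbf{Case 2: $z\in\Lambda_\infty$ is not the base point of a limit horoball.}
The ray from $o$ to $z$ contains points, arbitrarily far out, that lie in no limit horoball. For large $n$, such a point has height at most $2$ in every chart, so \eqref{small_eqn} applies to it. Hence Lemma~\ref{la_lem} applies to $h_n$ at $z$, at the corresponding scale. Using $N$ such scales with disjoint annuli, we find a fixed neighborhood of $z$ whose image has diameter at most $C/\sqrt N$ for all large $n$.

\smallskip
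\noindent\textbf{Case 3: $z\in\Lambda$ is the limit of cusps $v_n$ whose horoballs converge.}
Take a point $x$ on the ray from $o$ to $z$, very deep in the limit horoball. By (K2), some nontrivial $\rho(\gamma)$ moves $x$ by at most $L+2r_0$. For large $n$, the element $\rho_n(\gamma)$ then preserves the horoball at $v_n$, so $\gamma$ fixes $v_n$. Thus $v_n$ is a fixed cusp $v$, and the charts at $v$ converge.

For large $s$, consider the arc $\phi_n(\{\xi=s,\ \im w\geq2\})$. In the chart, its endpoints lie within distance $1$ of $2i\pm(s-2)$. Complete it to a closed curve $\mathcal J_s$, using two short segments and the lower half of the circle $|W-2i|=s-2$. We claim that for each large $r$ there is an $s\in[r,2r]$ with
\begin{equation}\label{tent_eqn}
\diam h_n(\mathcal J_s)^2\leq C\area h_n(\{r/4<|W|<4r\}).
\end{equation}

For the upper arcs, the Beltrami coefficient of $h_n\circ\phi_n$ is at each point either $0$ or $t_n\mu_H$. By the coarea formula, the Cauchy--Schwarz inequality and Lemma~\ref{H_lem}(4), the average length of their images is at most a constant times the square root of the area in \eqref{tent_eqn}. The lower arcs are covered, with bounded overlap, by $O(r^2)$ unit disks to which Lemma~\ref{cusp_lem}(2) applies. Averaging as in Lemma~\ref{la_lem} gives the same bound for the diameters of their images. This proves \eqref{tent_eqn}. The curves $\mathcal J_s$ surround $v$, so we conclude as in Case~2.

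\smallskip
We turn to (2). If the inverses are not equicontinuous, then along a subsequence there are continua $E_n$ of definite diameter with $\diam h_n(E_n)\to0$. Say that a set \emph{collapses} if the diameters of its images under $h_n$ tend to zero.

All but countably many points $z$ have arbitrarily small balls $B(z,r)$ with the following property: if there are continua that cross $B(z,r)\setminus B(z,r/2)$ and whose $h_n$-images have diameters tending to zero, then $B(z,r)$ collapses. For $z\notin\Lambda_\infty$, this follows from Case~1 and local quasisymmetry. For $z\in\Lambda_\infty$ outside a countable set, the ray from $o$ to $z$ contains points, arbitrarily far out, that are moved at least $2\epsilon_0$ by every nontrivial element of $G_\infty$. Such a point is admissible for $G_n$ when $n$ is large, and the property follows from the bound on the defect there.

The $E_n$ accumulate on an uncountable set, so the union of all collapsing open balls is nonempty. Let $O$ be one of its components. Every continuum in $O$ collapses. By the property above, $\partial O$ is therefore countable, so $O$ is the complement of a countable set. Hence a continuum of diameter at least $1$ collapses. This is impossible, since $h_n$ is $\delta_0$-close to the identity, and so (2) holds.

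Finally, a uniform limit of homeomorphisms of the sphere has connected fibers. Over a point where the $h_n$ are equicontinuous, the fiber is a single point.
\end{proof}

Apply the proposition to a constant sequence of groups, with $t_n\to1$. This shows that every $G\in\overline{\cB}$ has a solution $h$ whose Beltrami coefficient on $\Delta$ is $\mu$ itself. It remains to account for the bounded part of the dilatation.

Since $P\in\mathcal H_d$, there is a quasiconformal homeomorphism $\Psi$ of $\overline{\D^*}$, fixing $\infty$ and $1$, that conjugates $z^d$ to $\beta$ near $\mathbb S^1$. Put $H_P=\Psi\circ H$. By Lemma~\ref{H_lem}(2), the map $h\circ\phi\circ H_P^{-1}$ is $K$-quasiconformal, where $K$ depends only on $M$ and $P$. So there is a $K$-quasiconformal map $k$ of $\Ch$, with zero dilatation off $h(\Delta)$, such that $k\circ h\circ\phi\circ H_P^{-1}$ is conformal and of the form $z+O(1/z)$. We call
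$$
\Phi=k\circ h
$$
a \emph{model} for $G$. It is conformal on $\Omega^+$.

\begin{lemma}\label{branch_lem}
For each $\gamma\in\Gamma_0$ there is a finite union $Z_\gamma$ of closed tiles and horodisks, independent of $G$, such that $\Phi\circ\rho(\gamma)\circ\Phi^{-1}$ is conformal off the closure of $\Phi(\phi(Z_\gamma))$, for every model $\Phi$.
\end{lemma}

\begin{proof}
The map $H_P$ conjugates $A$ to $\beta$ on all tiles of sufficiently high generation. On all but finitely many tiles, $\gamma$ is a composition of branches of $A$ and $A^{-1}$ between such tiles. So the Beltrami coefficient of $H_P$ is $\gamma$-invariant off finitely many tiles. Let $Z_\gamma$ consist of these tiles and the deep horodisks along $\sigma_\gamma$. Off the closure of $h(\phi(Z_\gamma))$, the map $h\circ\rho(\gamma)\circ h^{-1}$ is conformal by (S2), and it preserves the Beltrami coefficient of $k$.
\end{proof}

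\section{Rigidity}\label{rigidity_sec}

In this section we show that the model is unique, and we identify the limits of models along arbitrary convergent sequences. Admissible balls are now taken with respect to the base point $o$.

\begin{definition}\label{compatible_def}
A homeomorphism $\Phi$ of $\Ch$ is \emph{compatible} with $G\in\overline{\cB}$ if the following hold.
\begin{itemize}
\item[(C1)] $\Phi\circ\phi\circ H_P^{-1}$ is conformal on $\D^*$ and of the form $z+O(1/z)$.
\item[(C2)] $\Phi$ is quasiconformal on $\Omega^+$.
\item[(C3)] Each map $\Phi\circ\rho(\gamma)\circ\Phi^{-1}$ is conformal near all but finitely many points of $\Phi(\Lambda)$.
\item[(C4)] All but countably many points of $\Lambda$ are centers of arbitrarily small admissible balls whose $\Phi$-images have uniformly bounded eccentricity.
\end{itemize}
\end{definition}

By Lemmas~\ref{good_lem} and~\ref{branch_lem}, a model is compatible, and it takes \emph{all} sufficiently small admissible balls to sets of uniformly bounded eccentricity.

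We use the following case of a theorem of Ntalampekos \cite[Theorem~1.3]{Nta24}. Let $f$ be an orientation-preserving homeomorphism of $\C$. Suppose that every point outside a countable set has arbitrarily small open neighborhoods $N$ such that $N$ and $f(N)$ have uniformly bounded eccentricity. Then $f$ is quasiconformal.

\begin{proposition}\label{unique_prop}
Two homeomorphisms that are compatible with $G$ and have the same Beltrami coefficient on $\Omega^+$ are equal. In particular, $G$ has a unique model $\Phi_G$.
\end{proposition}

\begin{proof}
Let $\Phi_0=k\circ h$ be a model, let $\Phi$ be compatible, and put $f=\Phi\circ\Phi_0^{-1}$. By (C1) and (C2), $f$ is quasiconformal off $\Phi_0(\Lambda)$. At the points of $\Phi_0(\Lambda)$, use the neighborhoods $\Phi_0(B)$, with $B$ as in (C4). Ntalampekos's theorem shows that $f$ is quasiconformal.

By (C3), the Beltrami coefficient of $f$ on $\Phi_0(\Lambda)$ is invariant under the maps $\Phi_0\circ\rho(\gamma)\circ\Phi_0^{-1}$. If it did not vanish, it would define an invariant line field. Its pullback by the quasiconformal map $k$ would then contradict Proposition~\ref{line_prop}.

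So the Beltrami coefficient of $f$ vanishes on $\Phi_0(\overline\Delta)$, and is determined by that of $\Phi$ on $\Omega^+$. The normalization in (C1) then determines $f$.
\end{proof}

We write $\psi_G=\Phi_G\circ\phi\circ H_P^{-1}$. The next proposition is the key step in showing that the matings exhaust the boundary.

\begin{proposition}\label{exhaust_prop}
Let $G_n\to G$ in $\overline{\cB}$, and suppose that $\psi_{G_n}\to\psi$. Then $\psi=\psi_{G'}$ for a quasiconformal deformation $G'\in\overline{\cB}$ of $G$ supported on $\Omega^+$. If the convergence is strong, then $G'=G$ and $\Phi_{G_n}\to\Phi_G$ uniformly.
\end{proposition}

\begin{proof}
Write $\Phi_n=\Phi_{G_n}=k_n\circ h_n$, and pass to a subsequence as in Proposition~\ref{limit_prop}. Both $h_n\circ\phi_n$ and $\psi_{G_n}$ converge to injective maps, so the $K$-quasiconformal maps $k_n$ subconverge to a homeomorphism. Hence the conclusions of that proposition hold for $\Phi_n$. Let $\pi=\lim\Phi_n^{-1}$, and define $\Phi=\pi^{-1}$ on $\overline\Delta$. Then $\Phi\circ\phi\circ H_P^{-1}=\psi$. We will extend $\Phi$ to a compatible homeomorphism.

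\smallskip
\noindent\textbf{Step 1: the limiting action.}
Let $V$ be a component of $\Omega^+$. The set $V'=\pi^{-1}(V)$ is open and connected, and its boundary lies in the Jordan curve $\Phi(\partial V)$. So it is a Jordan domain bounded by this curve.

The sets $\phi_n(Z_\gamma)$ converge to the closure of $\phi(Z_\gamma)$, which lies in $\overline\Delta$ and meets $\Lambda$ in finitely many points. By Lemma~\ref{branch_lem} and a diagonal argument, the maps $\Phi_n\circ\rho_n(\gamma)\circ\Phi_n^{-1}$ subconverge, off the $\Phi$-image of this closure, to holomorphic maps $f_\gamma$ with
$$
\pi\circ f_\gamma=\rho(\gamma)\circ\pi.
$$
Here normality, and the fact that the limits are nowhere locally constant, both follow from the uniform convergence of $\Phi_n^{-1}$ to $\pi$. The maps $f_\gamma$ restrict to a conformal action of $\Gamma_0$ on $\pi^{-1}(\Omega^+)$, which is free and properly discontinuous because $\pi$ is equivariant.

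\smallskip
\noindent\textbf{Step 2: extending $\Phi$.}
The map $\Phi$ conjugates the actions of the stabilizer of $V$ on $\partial V$ and on $\partial V'$. The stabilizer acts on $V$ as a Fuchsian lattice. Hence it also acts on $V'$ as a lattice, with the same parabolic elements, and the boundary conjugacy extends to an equivariant quasiconformal map $V\to V'$. Choose such maps for the finitely many orbits of components, and extend $\Phi$ to $\Omega^+$ by equivariance.

The diameters of the domains $V$ tend to zero. So do those of the domains $V'$, because $\pi$ has point fibers over $\Lambda$. Thus $\Phi$ is a homeomorphism. It satisfies (C1) and (C2), and its Beltrami coefficient on $\Omega^+$ is $G$-invariant. It satisfies (C3) because $\Phi\circ\rho(\gamma)\circ\Phi^{-1}=f_\gamma$.

\smallskip
\noindent\textbf{Step 3: property (C4).}
Choose a $G$-invariant family of horodisks $O^+\subset\Omega^+$ at the punctures of $\Omega^+/G$. By the argument for \eqref{small_eqn}, we can take them so deep that they have visual diameter at most $1/100$ from every admissible point.

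The map $\pi\circ\Phi$ induces a proper self-map of $\Omega^+/G$ that is the identity on fundamental groups. So there is an invariant family of smaller horodisks $O\subset O^+$ with $\pi(\Phi(O))\subset O^+$. The complement of the horodisks $O$ in $\Omega^+$ is cocompact. Hence, for $\zeta\in V$ in this complement, the hyperbolic distance in $V'$ between $\Phi(\zeta)$ and the fiber $\pi^{-1}(\zeta)$ is uniformly bounded.

For $z\in\Lambda$ outside a countable set, the ray from $o$ to $z$ contains points, arbitrarily far out, that are moved at least $2\epsilon_0$ by every nontrivial element of the geometric limit. Such a point is admissible for $G$, and for $G_n$ when $n$ is large. Let $B(z,r)$ be the corresponding ball. The bound on the defect of $h_n$ at this point, and the quasiconformality of $k_n$, give in the limit
\begin{equation}\label{annulus_eqn}
\pi^{-1}\big(B(z,2r)\setminus B(z,r/2)\big)\subset\{u:\ s/C'\leq|u-\Phi(z)|\leq C's\}
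\end{equation}
for some $s>0$. Here $C'$ is independent of $z$ and $r$.

Let $\zeta\in\partial B(z,r)$. If $\zeta\in\overline\Delta$, or if $\zeta$ lies in a horodisk $O$, then $\Phi(\zeta)$ belongs to the left side of \eqref{annulus_eqn}. Otherwise $\Phi(\zeta)$ is at bounded hyperbolic distance, in some $V'$, from a point of that set. The function $\log|u-\Phi(z)|$ is uniformly Lipschitz for the hyperbolic metric of $V'$, since $V'$ is a simply connected domain in $\C\setminus\{\Phi(z)\}$. In all cases, $|\Phi(\zeta)-\Phi(z)|$ is comparable to $s$. This proves (C4).

\smallskip
\noindent\textbf{Step 4: identifying the limit.}
Let $\chi$ be the quasiconformal map whose Beltrami coefficient equals that of $\Phi$ on $\Omega^+$ and vanishes elsewhere, normalized so that $\chi\circ\phi=z+O(1/z)$. Put $G'=\chi G\chi^{-1}\in\overline{\cB}$.

The map $\Phi_{G'}\circ\chi$ satisfies (C1)--(C3) for $G$. Let $h_t'$ denote the quasiconformal solutions for $G'$. Then $h_t'\circ\chi$ and $h_t$ have the same Beltrami coefficient off $\Omega^+$, so the maps $h_t'\circ\chi\circ h_t^{-1}$ are uniformly quasiconformal. Letting $t\to1$, we see that $\Phi_{G'}\circ\chi\circ\Phi_G^{-1}$ is quasiconformal. Hence $\Phi_{G'}\circ\chi$ also satisfies (C4). By Proposition~\ref{unique_prop}, $\Phi=\Phi_{G'}\circ\chi$, and so $\psi=\psi_{G'}$.

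\smallskip
\noindent\textbf{Step 5: strong convergence.}
In this case $\pi$ is a homeomorphism and $\Lambda(G_n)\to\Lambda$. We claim that each $z\in\Omega^+$ has a neighborhood that is disjoint from $\Delta_n$ for large $n$.

If not, a fixed disk about $z$ lies in $\Delta_n$ for infinitely many $n$. As in Case~1 above, $z$ avoids the sufficiently deep horodisks of $G_n$. So some $\rho_n(\gamma_n)$ takes $z$ into a fixed compact subset of $\Delta$. By Koebe's theorem, these M\"obius maps subconverge. Their limit belongs to $G$ and takes $z$ into $\Delta$, which is absurd.

Thus $\pi^{-1}=\lim\Phi_n$ is conformal on $\Omega^+$, and in Step~2 we may take $\Phi=\pi^{-1}$. Then $G'=G$ and $\Phi=\Phi_G$.
\end{proof}

\begin{corollary}\label{compact_cor}
The closure of $\{\psi_G:G\in\cB\}$ is $\{\psi_G:G\in\overline{\cB}\}$.
\end{corollary}

\begin{proof}
Combine Proposition~\ref{exhaust_prop} with the compactness of $\overline{\cB}$ and (K3).
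\end{proof}

\section{Proofs of the main theorems}\label{proofs_sec}

It remains to pass from the univalent maps $\psi_G$ to the rational maps $R$.

\begin{lemma}\label{qf_lem}
Let $G\in\cB$, let $\Gamma$ uniformize $\Omega^+/G$, and let $R$ and $\psi$ be associated with $\Gamma$ as in Section~\ref{corr_subsec}. Then $\psi=\psi_G$, and $\Phi_G$ exhibits $R$ as a mating of $P$ and $G$.
\end{lemma}

\begin{proof}
Let $X_G:\D\to\Omega^+$ be the conformal conjugacy from $\Gamma$ to $G$. The conformal maps $\Phi_G\circ X_G$ and $\psi_G$ parametrize the two sides of a Jordan curve, and have the same welding homeomorphism as the maps $X$ and $\psi$ of (F1). By removability and our normalization, they are equal to $X$ and $\psi$. Condition (1) of Definition~\ref{mating_def} is now (F4). Condition (2) holds because $\psi_G^{-1}\circ\Phi_G\circ\phi=H_P$.
\end{proof}

\begin{lemma}\label{closure_lem}
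The set $\overline{\fB(P)}$ is compact. The map $R\mapsto\psi$ extends to a homeomorphism $R\mapsto\psi_R$ from $\overline{\fB(P)}$ onto $\{\psi_G:G\in\overline{\cB}\}$. The map $\psi_R$ conjugates $\beta$ to a branch of $F_R$.
\end{lemma}

\begin{proof}
Let $R_n\in\fB(P)$ correspond to $G_n\in\cB$. Pass to a subsequence so that $G_n\to G$ and $\psi_{G_n}\to\psi$, and put $U=\psi(\D^*)$. By Proposition~\ref{limit_prop}, the images of the vertices of $\Pi$ converge to $p$ distinct points of $\partial U$. By (F3), the critical values of $R_n$ therefore converge without collisions.

There are only finitely many coverings of degree $p$ with a given branch set, and they vary continuously with it. So along a subsequence there are M\"obius maps $m_n$ such that $R_n\circ m_n$ converges to a map of degree $p$. The points $m_n^{-1}(1)$, $m_n^{-1}(-1)$ and $m_n^{-1}(\infty)$ lie over three points that remain distinct. Hence $m_n$ subconverges, and $R_n\to R\in\mathrm{Rat}_p(\C)$. This proves compactness, and recovers the precompactness theorem of \cite{LMM25}.

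The branches $(R_n|_{\mathfrak D_n})^{-1}$ omit $0$ and $\pm1$. So they converge on $U$ to a branch of $R^{-1}$ that fixes $\infty$. With this branch, $R\circ\eta\circ R^{-1}=\psi\circ\beta\circ\psi^{-1}$. At an attracting or superattracting fixed point, a conjugacy tangent to the identity is unique. Hence $R$ determines $\psi$. The map $R\mapsto\psi_R$ is thus well defined and has closed graph, so it is continuous. Corollary~\ref{compact_cor} identifies its image.

Suppose that $\psi_R=\psi_{R'}=\psi$. Then $(R,R\circ\eta)$ and $(R',R'\circ\eta)$ both parametrize the Zariski closure of the graph of $\psi\circ\beta\circ\psi^{-1}$. The second coordinate has degree at least $d$ on this irreducible curve, and degree $d+1<2d$ on the parametrizing spheres. So both parametrizations are birational.

It follows that $R'=R\circ m$ for a M\"obius map $m$ that commutes with $\eta$. It fixes $\infty$, since near $\infty$ both maps parametrize the same germ of the graph. Thus $m=\pm\mathrm{id}$. Finally, $R(\pm1)$ and $R'(\pm1)$ are the radial limits of $\psi\circ H_P$ at $\pm1$, and these two limits are distinct. Hence $R'=R$.
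\end{proof}

Let $R_G$ be the point of $\overline{\fB(P)}$ with $\psi_{R_G}=\psi_G$. By Lemma~\ref{closure_lem}, the map $G\mapsto R_G$ is onto.

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $G\in\overline{\cB}$. By (K3), there are groups $G_n\in\cB$ converging strongly to $G$. By Proposition~\ref{exhaust_prop} and Lemma~\ref{closure_lem}, $\Phi_{G_n}\to\Phi_G$ uniformly and $R_{G_n}\to R_G$. Each $z\notin\Delta$ is a limit of points $z_n\notin\Delta_n$. So condition (1) of Definition~\ref{mating_def} passes to the limit from Lemma~\ref{qf_lem}. Condition (2) holds by construction. Thus $R_G$ is a mating of $P$ and $G$.

Now suppose that $R$ is a mating of $P$ with both $G$ and $G'$, through $\Phi$ and $\Phi'$. By (K4) and condition (2), we have $\Phi\circ\phi=\Phi'\circ\phi'$ on $\mathbb S^1$. So $\phi$ and $\phi'$ make the same identifications, and the two groups have the same $c$ and $\lambda$.

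The homeomorphism $(\Phi')^{-1}\circ\Phi$ is equivariant on $\Lambda$ and conformal on $\Omega^+$. A conformal map of a Jordan domain is determined by its boundary values, so this homeomorphism is also equivariant on $\Omega^+$. Hence the groups have the same $Y$, and $G=G'$ by (K4). This proves the uniqueness assertion, and shows that $G\mapsto R_G$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $R=R_G$. Then $\psi_R\circ H_P=\Phi_G\circ\phi$. So $\psi_R$ extends continuously to $\mathbb S^1$, and its identifications correspond under $H_P$ to those of $\phi$. Condition (1) of Definition~\ref{mating_def} identifies the quotient of $\Ch\setminus\overline{U_R}$ by $F_R$ with $\Omega^+/G$. Thus the end invariants of $R$ are those of $G$. The theorem now follows from Theorem~\ref{thmA} and (K4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
1) By Theorem~\ref{thmB}, $\partial U_R$ is locally connected, and hence so is its preimage under $R$. An invariant line field on the limit set of $\mathfrak C_R$ descends to an $F_R$-invariant line field on $\partial U_R=\Phi_G(\Lambda)$. Write $\Phi_G=k\circ h$. The pullback of this line field by $k$ would contradict Proposition~\ref{line_prop}.

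2) This is Proposition~\ref{exhaust_prop}, combined with Lemma~\ref{closure_lem}.

3) A sequence that converges to a point of $\cB$ converges strongly. For a boundary group of the four times punctured sphere, $\Omega^+/G$ is empty or a union of thrice punctured spheres, so $G'=G$ in part (2). Thus $G\mapsto R_G$ is a continuous bijection of compact Hausdorff spaces. Finally, these groups are commensurable with punctured torus groups, for which the closure of a Bers slice is a closed disk by Minsky's theorem \cite{Min99}.
\end{proof}

We close with two questions from \cite{LMM25} that our methods do not settle.

\begin{question}\leavevmode
\begin{enumerate}
\item Does the limit set of every $R\in\overline{\fB(P)}$ have zero area? The homeomorphism $\Phi_G$ is not quasiconformal, so this does not follow from (K1).
\item For spheres with at least five punctures, does the deformation $G'$ of Theorem~\ref{thmC}(2) depend on $P$? If it does, the natural bijection between the closures of two slices is discontinuous, as in the theorem of Kerckhoff and Thurston \cite{KT90}.
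\end{enumerate}
\end{question}

\end{document}
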